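\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Local Realization Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MUG}{MU^{(\!(C_4)\!)}}
\newcommand{\HZ}{H\underline{\Z}_{(2)}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}

\title{Kuhn's local realization conjecture via Real bordism theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

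\begin{document}

\begin{abstract}
We prove Kuhn's local realization conjecture for spectra at the prime $2$. As a consequence, a bounded below spectrum whose cohomology is a finitely generated unstable module has finite cohomology, which extends a theorem of Schwartz from spaces to spectra. The proof uses a $C_4$-equivariant Morava $K$-theory of height $2m$ built from the norm of Real bordism, and a gap theorem in which the length of the gap grows exponentially with $m$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview.}
We show that certain modules over the Steenrod algebra, made of a few widely spaced copies of a fixed finite module, are not the cohomology of any spectrum. The argument has two halves.
\begin{itemize}
\item \emph{Algebraic results.} We control extensions of $BP_*BP$-comodules of large degree modulo invariant prime ideals. From this we determine how the operations of a Morava $K$-theory of large height would act on a spectrum realizing such a module. On one class, they would act exactly as they do on a power of the orientation class of $\CP^\infty$.
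\item \emph{Topological results.} Following Beaudry--Hill--Shi--Zeng \cite{BHSZ}, we use the norm of Real bordism to build a Morava $K$-theory of height $2m$ on which $C_4$ acts through a formal group automorphism $x+tx^{2^m}+\cdots$. A gap theorem forces $C_4$ to fix the class in question, while the automorphism moves the power of the orientation class.
\end{itemize}

\subsection{Motivation}
All spectra are $2$-local, $H=H\F$, and $\A$ is the mod $2$ Steenrod algebra. We call an $\A$-module \emph{realizable} if it is the cohomology of a bounded below spectrum. Let $\Phi(k,k+d)$ be the subquotient of $H^*\mathbb{RP}^\infty=\F[w]$ with basis
\[ w^{2^k},\ w^{2^{k+1}},\ \ldots,\ w^{2^{k+d}}. \]
Adams's theorem on the Hopf invariant \cite{Adams} says that $\Phi(k,k+1)$ is not realizable for $k\geq 4$. In 1995, Kuhn \cite{Kuhn95} proposed that tensoring with a fixed finite module cannot repair this.

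\begin{conjecture}[Kuhn]
For every nonzero finite $\A$-module $M$ there is a $d>0$ such that $M\otimes\Phi(k,k+d)$ is not realizable for all sufficiently large $k$.
\end{conjecture}

Kuhn deduced this from Adams's theorem under a hypothesis on the action of the Bockstein on $M$. His aim was to show that the cohomology of a space is finite whenever it is finitely generated over $\A$. Schwartz \cite{Schwartz} proved that statement by establishing a weaker form of the conjecture, which excludes realization by a \emph{space}. Kuhn later gave a second proof \cite{Kuhn08}. Both arguments pass to iterated loop spaces and use cup products, so neither applies to spectra.

For spectra, the Bockstein is a serious obstacle. If $M=H^*(S^0/2)$, a realization of $M\otimes\Phi(k,k+1)$ gives an element of $\pi_{2^k-1}(S^0/2)$ detected by $h_k$, and hence an element of Kervaire invariant one. This $M$ is therefore covered by the theorem of Hill--Hopkins--Ravenel \cite{HHR}. As far as we know, the conjecture has remained open for general $M$.

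The detecting spectrum of \cite{HHR} has two limitations here. Its homotopy gap has length three, while $M$ may be arbitrarily wide. It has chromatic height four, while $M$ may be the cohomology of a complex of arbitrarily large type.

The work of Beaudry--Hill--Shi--Zeng \cite{BHSZ} lets us remove both. They describe a formal group law with an action of $C_{2^n}$ through the coefficients $t_i$ of the isomorphism attached to a generator $\gamma$. They show that truncating after $t_m$ and inverting $t_m$ leads to a Lubin--Tate theory of height $2^{n-1}m$, whose maximal ideal is generated by the orbits of $t_1,\ldots,t_{m-1}$ and $t_m-\gamma t_m$. Since these generators come in orbits, they can be killed equivariantly. What remains has large height and very sparse homotopy groups, and the sparseness produces a long gap.

\subsection{Main results}

\begin{theorem}\label{thm:kuhn}
The Local Realization Conjecture is true. Moreover, $d$ and the lower bound on $k$ depend only on the difference between the top and bottom degrees of $M$.
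\end{theorem}

The tensor product structure plays no role in the proof. Only the degrees and one composite of Steenrod squares matter.

\begin{definition}
A finite spectrum $X$ is \emph{$(k,d,\ell)$-sparse} if $H^iX=0$ unless
\[ 2^{k+a}-\ell\leq i\leq 2^{k+a}\qquad\text{for some } 0\leq a\leq d. \]
We call this range of degrees the \emph{$a$-th cluster}. We write
\[ \Theta_{k,d}=\Sq^{2^{k+d-1}}\cdots\Sq^{2^{k+1}}\Sq^{2^k}. \]
\end{definition}

\begin{theorem}\label{thm:main}
For every $\ell\geq0$ there are integers $d$ and $k_0$ such that, if $k\geq k_0$ and $X$ is $(k,d,\ell)$-sparse, then $\Theta_{k,d}$ vanishes on $H^{2^k}X$.
\end{theorem}

We also obtain a stable form of Schwartz's theorem.

\begin{theorem}\label{thm:unstable}
Let $X$ be a bounded below spectrum. If $H^*X$ is a finitely generated unstable $\A$-module, then $H^*X$ is finite.
\end{theorem}

The proof of Theorem~\ref{thm:main} follows the pattern of detection, periodicity and gap introduced in \cite{HHR}. Its three ingredients are as follows. Let $\MUG=N_{C_2}^{C_4}MU_{\mathbb R}$, and let $\gamma$ generate $C_4$.

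\begin{theorem}\label{thm:model}
For each $m\geq1$ there are maps of $\MUG$-modules $\MUG\to\Omega\to\cK$ with the following properties.
\begin{enumerate}
\item The underlying spectrum of $\cK$ is a finite wedge of suspensions of $K(2m)$, and $\pi^e_*\cK=\F[t^{\pm1}]$ with $|t|=2(2^m-1)$.
\item The generator $\gamma$ fixes $\pi_*^e\cK$, and it acts on $\cK^*\CP^\infty=\cK^*[\![x]\!]$ by
\[ \gamma(x^i)=(x+tx^{2^m}+\text{higher terms})^i. \]
\end{enumerate}
\end{theorem}

\begin{theorem}[Gap]\label{thm:gap}
For each $m\geq 1$ there is an integer $\nu$ with the following property. Let $j\geq1$, let $s$ be divisible by $2^\nu$, and suppose that neither $s$ nor $2s$ is congruent modulo $2^m-1$ to one of $1,\ldots,j$. Then
\[ \pi_{4s-j}^{C_4}\Omega=0. \]
\end{theorem}

\begin{theorem}[Detection]\label{thm:detection}
Fix $\ell\geq 0$, and let $m$ be sufficiently large. Put $K=K(2m)$, $N=2^{m-2}$ and $P=\CP^{2^mN}$. For all sufficiently large $k\equiv m-1\pmod{2m}$, the following holds. Let $X$ be $(k,m,\ell)$-sparse, and let $e\in H^{2^k}X$ satisfy $\Theta_{k,m}e\neq0$. Then the Atiyah--Hirzebruch spectral sequence identifies $H^{2^k}X$ with $K^{2^k}X$, and the classes
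\[ e\in K^*X\qquad\text{and}\qquad x^N\in K^*P \]
have the same annihilator in the algebra $K^*K$ of stable operations.
\end{theorem}

\begin{remark}
The group $C_4$ is needed because its generator has its first nontrivial coefficient at \emph{half} the height. The $m+1$ clusters then occupy distinct degrees modulo the period of $K(2m)$. For $C_2$, the height would equal $m$ and the clusters would overlap.
\end{remark}

We have not tried to optimize $d$. We do not know whether $d=1$ always suffices, and we do not treat odd primes.

\subsection{Summary of the contents}
Sections~\ref{sec:fgl} and \ref{sec:comodules} are algebraic. The first describes a formal group law of height $2m$ with its $C_4$-action, and the second studies extensions of comodules. Section~\ref{sec:detection} proves Theorem~\ref{thm:detection}. In Section~\ref{sec:model} we construct $\Omega$ and $\cK$, and in Section~\ref{sec:gap} we prove Theorem~\ref{thm:gap}. Section~\ref{sec:proofs} combines these to prove Theorems~\ref{thm:kuhn}, \ref{thm:main} and \ref{thm:unstable}.

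Spectra of finite type are given minimal cell structures, so that the cells correspond to a basis of mod $2$ homology. We write $X^{(i)}$ for the $i$-skeleton.

\section{Formal group laws with $C_4$-action}\label{sec:fgl}

In this section we describe the formal group law that $\cK$ will carry. We use the generators of \cite{HHR}, so that we can later quote the Reduction Theorem directly.

Let $\cR=\pi_*^e\MUG$. Let $x$ be the complex orientation coming from the first smash factor, and let $F$ be its formal group law. Then $\gamma x=\psi(x)$ for a strict isomorphism $\psi\colon F\to F^\gamma$, and $\gamma^2x=-[-1]_F(x)$. By \cite[Section 5.4]{HHR}, there are classes $\bar r_i\in\pi^{C_2}_{i\rho_2}\MUG$ whose underlying classes $r_i$ satisfy
\[ \cR=\Z_{(2)}[r_1,\gamma r_1,r_2,\gamma r_2,\ldots],\qquad |r_i|=2i,\qquad \gamma^2r_i=(-1)^ir_i. \]
When $i+1$ is a power of $2$, the class $r_i$ agrees modulo decomposables with the coefficient of $x^{i+1}$ in $\psi$.

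Fix $m\geq1$, and put $\mu=2^m-1$ and $r=r_\mu$. Let $J\subset\cR$ be the invariant ideal generated by the regular sequence
\begin{equation}\label{eq:J}
r_i,\ \gamma r_i\quad(i\neq\mu),\qquad r-\gamma r,\qquad \gamma(r-\gamma r)=r+\gamma r.
\end{equation}
Then $\cR/J=\Z_{(2)}[r]/(2r)$. Inverting $r$ gives $\F[t^{\pm1}]$, where $t$ is the image of $r$, and $\gamma$ acts trivially on this ring. Let $\Gamma$ be the image of $F$ over $\F[t^{\pm1}]$.

\begin{proposition}\label{prop:height}
The series $\psi$ reduces to an automorphism of $\Gamma$, and
\[ \psi(x)=x+tx^{2^m}+\cdots,\qquad [2]_\Gamma(x)=t^{2^m+1}x^{2^{2m}}+\cdots. \]
In particular, $\Gamma$ has height $2m$.
\end{proposition}

\begin{proof}
We have $\Gamma^\gamma=\Gamma$, so $\psi$ is an automorphism. The ring $\F[t^{\pm1}]$ vanishes in degrees strictly between $0$ and $|t|$. This kills the lower coefficients of $\psi$ and all decomposables of $\cR$ of degree $|t|$, and gives the first formula.

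The formula for $\gamma^2x$ says that $\psi^2=-1$ in the endomorphism ring of $\Gamma$. Hence $(\psi-1)^2=-2\psi$. The endomorphism $\psi-1$ has leading term $tx^{2^m}$, and $-\psi$ has leading term $x$. The second formula follows.
\end{proof}

\begin{remark}
The ideal $J$ is the counterpart in $\cR$ of the maximal ideal of the Lubin--Tate model of \cite[Theorem 1.3]{BHSZ}. Proposition~\ref{prop:height} is the form taken on the residue field by the recursion formula \cite[Theorem 1.1]{BHSZ}.
\end{remark}

\section{Comodules modulo invariant prime ideals}\label{sec:comodules}

In this section we show that, in large degrees, the $0$-line and the $1$-line of a fixed comodule become very simple modulo $I_n=(2,v_1,\ldots,v_{n-1})$ for $n$ large. We write $\Ext^{*,*}(L)$ for $\Ext^{*,*}_{BP_*BP}(BP_*,L)$. We use three classical facts, each for $n\geq2$.
\begin{enumerate}
\item[(A)] $\Ext^0(BP_*/I_n)=\F[v_n]$. This is Landweber's theorem \cite[Theorem 4.3.2]{Ravenel}.
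\item[(B)] $\Ext^1(v_n^{-1}BP_*/I_n)$ is finite dimensional over $\F[v_n^{\pm1}]$ \cite[Theorems 6.1.1 and 6.3.12]{Ravenel}.
\item[(C)] $\Ext^0(v_{n+1}^{-1}BP_*/(I_n,v_n^\infty))$ is spanned by classes $1/v_n^j$ and $x_{n+1,i}^s/v_n^j$ with $s\in\Z$. Here each $x_{n+1,i}$ is a polynomial in $v_n$, $v_{n+1}^{\pm1}$ and $v_{n+2}$ that is congruent to $v_{n+1}^{2^i}$ modulo $v_n$. This is the computation of Miller--Ravenel--Wilson \cite[Theorem 5.10]{MRW}.
\end{enumerate}
From (C) we need only that no other generator $v_i$ appears.

\begin{lemma}\label{lem:rankone}
Let $n\geq2$. For all sufficiently large $w$, the image of
\[ \Ext^{1,2w}(BP_*/I_n)\longrightarrow\Ext^{1,2w}(BP_*/I_{n+3}) \]
is spanned by the class of $t_1^w$ if $w$ is a power of $2$, and is zero otherwise.
\end{lemma}

\begin{proof}
By (B), finitely many classes $c_i\in\Ext^1(BP_*/I_n)$ span this group after inverting $v_n$. Let $z$ be a class whose degree exceeds that of every $c_i$. Then $z$ differs from a combination of classes $v_n^{b_i}c_i$, with $b_i>0$, by a $v_n$-power torsion class. Multiples of $v_n$ vanish modulo $I_{n+3}$, so we may assume that $v_n^az=0$ for some $a$.

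In that case $z$ is represented by the cocycle $(\eta_Ry-\eta_Ly)/v_n^a$, where $y\in BP_*/I_n$ is invariant modulo $v_n^a$. The map $y\mapsto y/v_n^a$ embeds $BP_*/(I_n,v_n^a)$ in the comodule of (C). We may therefore take $y\in\F[v_n,v_{n+1},v_{n+2}]$. The cocycle then involves no $v_i$ with $i>n+2$, so modulo $I_{n+3}$ it is a polynomial in the $t_i$ with coefficients in $\F$.

Reducing further modulo $(2,v_1,v_2,\ldots)$ shows that this polynomial is primitive in the double $\F[t_1,t_2,\ldots]$ of the dual Steenrod algebra. The only nonzero homogeneous primitives there are the $t_1^{2^b}$.
\end{proof}

\begin{proposition}\label{prop:devissage}
Let $L$ be a finitely presented comodule concentrated in degrees $\geq0$. There is an integer $n$ such that the following hold for all sufficiently large $k$.
\begin{enumerate}
\item Every primitive of $L$ of degree $2^k-1$ lies in $I_nL$.
\item The image in $\Ext^{1,2^k}(L/I_nL)$ of every class in $\Ext^{1,2^k}(L)$ is represented by a cocycle $t_1^{2^{k-1}}\otimes z$ with $z\in L_0$.
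\end{enumerate}
\end{proposition}

\begin{proof}
Choose $n_0\geq2$ so that $L$ has a presentation with generators and relations in degrees less than $|v_{n_0}|$. Modulo $I_{n_0}$ the presentation matrix has entries in $\F$. So $L/I_{n_0}L$ is free over $BP_*/I_{n_0}$, on classes $y_1,\ldots,y_p$ which we list in order of increasing degree. For $n\geq n_0$, the span $L_j(n)$ of $y_1,\ldots,y_j$ in $L/I_nL$ is a subcomodule, and
\[ L_j(n)/L_{j-1}(n)\cong\Sigma^{|y_j|}BP_*/I_n. \]

Take a primitive of $L_j(n)$ of degree greater than $|y_j|$. By (A), its image in this quotient is a multiple of $v_n$. So its reduction modulo $I_{n+1}$ lies in $L_{j-1}(n+1)$. Repeating this $p$ times proves (1).

Now take a class in $\Ext^{1,2^k}(L_j(n))$, and suppose that $|y_j|>0$. For large $k$, the number $2^k-|y_j|$ is large and is not a power of $2$. By Lemma~\ref{lem:rankone}, the image of the class in the quotient vanishes modulo $I_{n+3}$. So the reduction of the class comes from $L_{j-1}(n+3)$. After at most $p$ steps we reach the span of the $y_j$ of degree $0$, which is a direct sum of copies of some $BP_*/I_n$. One more application of Lemma~\ref{lem:rankone} proves (2).

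Both conclusions persist when $n$ is increased, so one $n$ serves for both.
\end{proof}

\section{Operations in Morava $K$-theory and detection}\label{sec:detection}

In this section we prove Theorem~\ref{thm:detection}. Let $h\geq 2$, $K=K(h)$ and $q=|v_h|=2^{h+1}-2$. Write $\iota\colon BP\to K$ for the orientation.

\subsection{The algebra of operations}
Let $\cO=K^*K$. For $\phi\in\cO$, the map $\phi\iota$ lies in $K^*BP=\Hom_{BP_*}(BP_*BP,K_*)$. This defines a pairing $\langle\phi,-\rangle$ on $BP_*BP$. The next result is well known. We include a proof to make clear that it does not require $K$ to be commutative.

\begin{proposition}\label{prop:operations}
The element $v_h$ is central in $\cO$. The kernel $\mathfrak q$ of $\iota^*\colon\cO\to K^*BP$ is a two-sided ideal. It is generated as a left ideal by Bocksteins $Q_0,\ldots,Q_{h-1}$, where $Q_i$ has degree $2^{i+1}-1$. The quotient $\cO/\mathfrak q$ is the algebra dual to
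\[ \Sigma(h)=K_*\otimes_{BP_*}BP_*BP\otimes_{BP_*}K_*. \]
For $y\in BP_*X$, the class $\phi(\iota y)$ is obtained by pairing $\phi$ with the coaction on $y$.
\end{proposition}

\begin{proof}
Write $K=E(h)/(v_0,\ldots,v_{h-1})$ as an $MU$-module, and let $Q_i$ be the Bockstein of $v_i$. For any $MU$-module $Y$, the group $K_*Y$ is a module over $MU_*MU$ on which $\eta_L(I_h)$ acts as zero. Since $I_h$ is invariant, $\eta_R(I_h)$ acts as zero as well, and $\eta_R(v_h)$ acts as $\eta_L(v_h)$. As $\cO$ is the $K_*$-linear dual of $K_*K$, this shows that $v_h$ is central.

It also shows that each of the $h$ cofiber sequences defining $K$ is short exact in $K$-homology. Hence $K_*E(h)=\Sigma(h)$ injects into $K_*K$, and its image is the intersection of the kernels of the $Q_i$. The map $K_*BP\to K_*E(h)$ is surjective. Dualizing, we find that $\mathfrak q=\sum\cO Q_i$ and that $\cO/\mathfrak q$ is dual to $\Sigma(h)$.

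Finally, for homogeneous $\phi$ we can write $\phi\iota=v_h^{-a}\iota\theta$ with $\theta\in BP^*BP$. Indeed, for degree reasons only finitely many monomials in the $t_i$ pair with $\phi$ to give a negative power of $v_h$. It follows that $\mathfrak q\phi\subset\mathfrak q$. It also follows that the product in $\cO/\mathfrak q$, and the action on classes $\iota y$, are induced by those of $BP^*BP$.
\end{proof}

Depending on conventions, the conjugation of $BP_*BP$ enters the last statement. It fixes $t_1^{2^b}$ modulo $2$ and will not affect us.

From now on we set $v_h=1$, so that everything is graded by $\Z/q$. In $\Sigma(h)$ we then have $t_1^{2^h}=t_1$. The algebra $\cO/\mathfrak q$ is complete and local with residue field $\F$. By \cite[Theorem 6.3.12]{Ravenel}, the primitives of $\Sigma(h)$ are spanned by the $t_1^{2^{b-1}}$ for $1\leq b\leq h$, together with two classes of degree $0$. So $\cO/\mathfrak q$ is topologically generated by operations
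\begin{equation}\label{eq:generators}
\phi_1,\ldots,\phi_h,\ \phi',\ \phi''
\end{equation}
that pair to zero with $1$. Here $\phi_b$ has degree $2^b$ and satisfies $\langle\phi_b,t_1^{2^{b-1}}\rangle=1$, while $\phi'$ and $\phi''$ have degree $0$. The action of $\cO$ on the cohomology of a finite spectrum is continuous.

\subsection{Two clusters}
The differentials in the Atiyah--Hirzebruch spectral sequence for $K$ have length $jq+1$ with $j\geq1$. So if the cells of $Z$ lie in dimensions $[0,c]$ with $c<q$, there is a natural isomorphism $K_*Z\cong K_*\otimes H_*Z$. It is compatible with the maps from $BP_*Z$.

\begin{proposition}\label{prop:two}
For every $\ell\geq0$ there are integers $c\geq\ell$, $n$ and $k_1$ with the following property. Let $h\geq n$ and $k\geq k_1$, and suppose that $2^k\equiv2^\kappa\pmod q$ with $c+1<2^\kappa<q$. Let $Z$ be a finite spectrum with cells in dimensions $[0,\ell]$, and let $Y$ be the cofiber of a map $f\colon S^{2^k-1}\to Z$. Then $K_*Y=K_*Z\oplus K_*\epsilon$, where $\epsilon\in K_{2^k}Y$ is the class of the top cell. For every $\phi\in\cO$,
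\begin{equation}\label{eq:two}
\phi\epsilon=\langle\phi,1\rangle\,\epsilon+\langle\phi,t_1^{2^{k-1}}\rangle\,\Sq^{2^k}\epsilon.
\end{equation}
Here $\Sq^{2^k}\epsilon\in H_0Z=K_0Z$ is the value of the map $\Sq^{2^k}\colon H\to\Sigma^{2^k}H$ on the top class of $H_*Y$.
\end{proposition}

\begin{proof}
We first construct a spectrum that depends only on $\ell$. Let
\[ Z_1=\bigvee_{i=0}^{\ell}\Sigma^iH^{(\ell)}, \]
and let $n_1$ be the integer given by Proposition~\ref{prop:devissage} for $BP_*Z_1$. Choose a skeleton $V$ of $H$ so large that $I_{n_1}$ annihilates the bottom class of $BP_*V$, and put $Z'=Z_1\wedge V$. The inclusion $Z_1\to Z'$ of the bottom cell of $V$ is injective in mod $2$ homology, and it kills $I_{n_1}BP_*Z_1$.

Let $c$ be the dimension of $Z'$, and let $n$ be the integer given by Proposition~\ref{prop:devissage} for $BP_*Z'$. Choose $k_1$ with $2^{k_1}>c+1$, large enough for both applications of that proposition.

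The description of $K_*Y$ holds because $K_{2^k}Z=K_{2^k-1}Z=0$. The two sides of \eqref{eq:two} agree on the top cell, so their difference lies in $K_*Z\cong K_*\otimes H_*Z$. Every homogeneous class in $H^*Z$ is pulled back along some map $Z\to Z_1$. It therefore suffices to prove \eqref{eq:two} after pushing forward along each composite
\[ g\colon Z\longrightarrow Z_1\longrightarrow Z'. \]

Let $Y'$ be the cofiber of $gf$. The Hurewicz image of $f$ in $BP_*Z_1$ is primitive, so it lies in $I_{n_1}BP_*Z_1$ by Proposition~\ref{prop:devissage}(1). Hence it vanishes in $BP_*Z'$, and we have an extension of comodules
\[ 0\longrightarrow BP_*Z'\longrightarrow BP_*Y'\longrightarrow\Sigma^{2^k}BP_*\longrightarrow0. \]
By Proposition~\ref{prop:devissage}(2), the generator on the right lifts to a class $y$ whose coaction is
\[ 1\otimes y+t_1^{2^{k-1}}\otimes z\pmod{I_n},\qquad z\in BP_0Z'. \]
The Thom map sends $t_1^{2^{k-1}}$ to $\xi_1^{2^k}$, so the image of $z$ in $H_0Z'$ is $g_*\Sq^{2^k}\epsilon$. Since $K_{2^k}Z'=0$, the class $\iota y$ is the image of $\epsilon$. As $h\geq n$, Proposition~\ref{prop:operations} now gives \eqref{eq:two} in $K_*Y'$. The map $K_*Z'\to K_*Y'$ is injective, so this completes the proof.
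\end{proof}

\subsection{Proof of the detection theorem}

\begin{proof}[Proof of Theorem~\ref{thm:detection}]
Let $c$, $n$ and $k_1$ be as in Proposition~\ref{prop:two}. Choose $m$ with $2m\geq n$ and $2^{m-1}>c+1$, and put $h=2m\geq 4$. Let $k\geq k_1$ with $k\equiv m-1\pmod h$. Then
\[ 2^{k+a}\equiv2^{m-1+a}\pmod q. \]
So, modulo $q$, the clusters of $X$ occupy disjoint and nonadjacent intervals in $[1,2^{h-1}]$. The Atiyah--Hirzebruch spectral sequences of $X$ and of its skeletal subquotients therefore collapse. Each group $K^iX$ is naturally identified with the mod $2$ cohomology of $X$ in a single degree, or is zero.

Let $e_a=\Theta_{k,a}e$ for $0\leq a\leq m$, with $e_0=e$, and let $e_{m+1}=0$. We regard $e_0,\ldots,e_m$ as nonzero classes in $K^*X$. We claim that
\begin{equation}\label{eq:action}
Q_ie_a=0,\qquad \phi'e_a=\phi''e_a=0,\qquad
\phi_be_a=\begin{cases}e_{a+1}&b=m-1+a,\\0&\text{otherwise.}\end{cases}
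\end{equation}

The operations $\phi'$ and $\phi''$ vanish on $K_*$, so they act trivially on the spectral sequence. They have degree $0$, and only one filtration contributes to the degree of $e_a$. So they kill $e_a$.

Now let $\phi$ be one of the $Q_i$ or $\phi_b$. Its degree $j$ is $2^b-1$ or $2^b$ for some $1\leq b\leq h$. We have $2^{m-1+a}+j<q$. So if $\phi e_a$ lies in a nonzero group, then it lies in a cluster $a'>a$, and
\[ j+i=2^{m-1+a}(2^{a'-a}-1)\qquad\text{for some }0\leq i\leq\ell. \]
If $a'\geq a+2$, the right-hand side differs from every power of $2$ by at least $2^{m-1}>\ell+1$. This is impossible, so $a'=a+1$.

We may therefore compute $\phi e_a$ in the subquotient $X^{(2^{k+a+1})}/X^{(2^{k+a}-1)}$. The $2^{k+a+1}$-fold suspension of its Spanier--Whitehead dual is obtained from a spectrum $Z$ with cells in dimensions $[0,\ell]$ by attaching cells of dimension $2^{k+a}$. The class $e_a$ is represented by a sum of these cells, with attaching map $f\colon S^{2^{k+a}-1}\to Z$. Proposition~\ref{prop:two} applies to $f$ and gives
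\[ \phi e_a=\langle\phi,t_1^{2^{k+a-1}}\rangle\,e_{a+1}=\langle\phi,t_1^{2^{m-2+a}}\rangle\,e_{a+1}. \]
This proves \eqref{eq:action}.

Next consider the classes $x_a=x^{2^aN}\in K^{2^{m-1+a}}P$. They are nonzero for $a\leq m$, and $x_{m+1}=0$. They come from $BP^*P$, so the $Q_i$ kill them. Modulo $I_h$, the formal group law of $BP$ is additive in degrees below $2^h$, and $2^mN<2^h$. So the total operation on $x_a$ is
\[ \sum_{i=0}^{m-a}t_i^{2^aN}x_{a+i}. \]
For $i\geq2$, the coefficient has degree $2^{m-1+a}(2^i-1)$. This lies strictly between $0$ and $q$ and is not a power of $2$, so the coefficient pairs to zero with all the operations \eqref{eq:generators}. Hence the $x_a$ also satisfy \eqref{eq:action}.

By Proposition~\ref{prop:operations}, the classes killed by all the $Q_i$ form an $\cO$-submodule on which $\cO$ acts through $\cO/\mathfrak q$. This quotient is topologically generated by \eqref{eq:generators}. So $e_a\mapsto x_a$ defines an isomorphism $\cO e_0\cong\cO x_0$ of $\cO$-modules, and the theorem follows.
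\end{proof}

\section{An equivariant Morava $K$-theory}\label{sec:model}

In this section we construct $\Omega$ and $\cK$ and prove Theorem~\ref{thm:model}. Write $G=C_4$, $R=\MUG$, $h=2m$ and $\mu=2^m-1$, and let $\rho$ be the real regular representation of $G$.

For $\bar y\in\pi_{i\rho_2}^{C_2}R$, the method of twisted monoid rings \cite[Section 2.4]{HHR} gives an $R$-module $R/(G\cdot\bar y)$. Its underlying module is the iterated cofiber of $y$ and $\gamma y$. Let
\[ \Omega_0=R/(G\cdot\bar r_i: i\neq\mu). \]
Quotients of this kind, in which a single orbit of generators survives, were studied by Beaudry--Hill--Lawson--Shi--Zeng \cite{BHLSZ} as analogues of connective integral Morava $K$-theory.

Let $\bar v\in\pi^{C_2}_{(2^h-1)\rho_2}MU_{\mathbb R}$ be the coefficient of $x^{2^h}$ in the $2$-series of the Real formal group law, and let $v$ be its underlying class. Define
\[ D=N_{C_2}^G\bar v\in\pi^G_{(2^h-1)\rho}R,\qquad
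\Omega=D^{-1}\Omega_0,\qquad
\cK=\Omega\wedge_RR/\bigl(G\cdot(\bar r_\mu-\gamma\bar r_\mu)\bigr). \]

\begin{proof}[Proof of Theorem~\ref{thm:model}]
The underlying spectrum of $\cK$ is obtained from $MU\wedge MU$ by killing the regular sequence \eqref{eq:J} and inverting $v\cdot\gamma v$. In $\cR/J=\Z_{(2)}[r]/(2r)$, this element is a multiple of $r$. By Proposition~\ref{prop:height}, it maps to $t^{2(2^m+1)}$ in $\F[t^{\pm1}]$. Hence $\pi_*^e\cK=\F[t^{\pm1}]$.

A localized regular quotient of an even commutative ring spectrum has an associative product \cite{Strickland}. So the underlying spectrum of $\cK$ is a field, and is therefore a wedge of suspensions of a Morava $K$-theory \cite[Section 1]{HS}. Its formal group law is $\Gamma$, so this Morava $K$-theory is $K(h)$. The wedge is finite because each homotopy group is. This proves (1).

Part (2) follows from Proposition~\ref{prop:height}, because $R^*\CP^\infty\to\cK^*\CP^\infty$ is equivariant.
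\end{proof}

Since $\gamma$ fixes the coefficients, the formula in (2) is unaffected by a strict change of coordinate. From now on we take $x$ to be the $2$-typical coordinate coming from $BP\to MU\to R$.

\section{Periodicity and the gap}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. We begin with a periodicity statement. It is less precise than the one in \cite[Section 9]{HHR}, and correspondingly easier.

\begin{proposition}\label{prop:period}
There is an integer $\nu$ such that $\Sigma^{4s}\Omega\simeq\Sigma^{s\rho}\Omega$ whenever $2^\nu$ divides $s$.
\end{proposition}

\begin{proof}
Geometric fixed points carry the Real formal group law to the formal group law of unoriented bordism, whose $2$-series is zero. So $\Phi^{C_2}\bar v=0$, and hence $\Phi^{C_2}D=0$ and $\Phi^GD=0$. It follows that $R'=D^{-1}R$ and $\Omega$ have contractible geometric fixed points for both nontrivial subgroups of $G$.

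Let $\lambda$ be the faithful $2$-dimensional representation of $G$. Then $S^{\infty\lambda}\wedge R'$ is contractible, so some power $a_\lambda^j$ of the Euler class acts as zero on $R'$. The map
\[ R'\longrightarrow F(S(j\lambda)_+,R') \]
therefore has an equivariant retraction.

The reduced real $K$-theory of the lens space $S(j\lambda)/G$ is a finite $2$-group. So for some $\nu$ the bundle associated to $2^\nu\rho$ is stably trivial. For $s=2^\nu$, a trivialization gives a class in $\pi^G_{4s-s\rho}F(S(j\lambda)_+,R')$. Its underlying class is $\pm1$, because $\pi_*^eR'$ is even and $S(j\lambda)$ is a sphere of odd dimension.

The retraction now gives $u\in\pi^G_{4s-s\rho}R'$ with underlying class $\pm1$. Multiplication by $u$ is an underlying equivalence $\Sigma^{4s}\Omega\to\Sigma^{s\rho}\Omega$. It is an equivariant equivalence because the other geometric fixed points vanish. Powers of this equivalence and of its inverse handle all multiples of $2^\nu$.
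\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Proposition~\ref{prop:period}, the group in question is $\pi^G_{s\rho-j}\Omega$. This is a colimit of groups $\pi^G_{s'\rho-j}\Omega_0$ with $s'\equiv s\pmod{2^h-1}$. Since $\mu$ divides $2^h-1$, each $s'$ satisfies the same congruence hypothesis as $s$.

The spectrum $\Omega_0$ is a module over the twisted monoid ring $S^0[G\cdot\bar r_\mu]$. The Reduction Theorem \cite[Theorem 6.5]{HHR} says that
\[ \Omega_0\wedge_{S^0[G\cdot\bar r_\mu]}S^0\simeq\HZ. \]
Filter by the degree of monomials, as in the proof of the Slice Theorem \cite[Section 6]{HHR}. The terms of this filtration become arbitrarily highly connected, and its quotients are wedges of spectra
\[ S^{i\mu\rho}\wedge\HZ\qquad\text{and}\qquad G_+\wedge_{C_2}S^{i\mu\rho_2}\wedge\HZ. \]
Their contributions to $\pi^G_{s'\rho-j}\Omega_0$ are
\[ \pi^G_{-j}\bigl(S^{-p\rho}\wedge\HZ\bigr)\ \text{ with } p=s'-i\mu,
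\qquad
\pi^{C_2}_{-j}\bigl(S^{-p\rho_2}\wedge\HZ\bigr)\ \text{ with } p=2s'-i\mu. \]
If $p\leq0$, these groups vanish by connectivity. If $p>0$, they are the reduced Bredon cohomology groups of $S^{p\rho}$ and $S^{p\rho_2}$ in degree $j$. These spheres are $p$-fold suspensions, so the groups vanish for $p>j$. The hypothesis excludes the remaining values $1\leq p\leq j$.
\end{proof}

\section{Nonrealization}\label{sec:proofs}

In this section we prove the three nonrealization theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$ large enough for Theorem~\ref{thm:detection}, and such that $2^{m-3}>\ell+1$. Put $d=3m$ and $\mu=2^m-1$. Choose $k_0\geq\nu+2$ large enough for Theorem~\ref{thm:detection}, where $\nu$ is as in Theorem~\ref{thm:gap}.

Suppose that the theorem fails for some $k\geq k_0$. One of $k,\ldots,k+2m-1$ is congruent to $m-1$ modulo $2m$. We replace $k$ by this number and pass to a skeletal subquotient. We then have a $(k,m,\ell)$-sparse spectrum $X$ with $k\equiv m-1\pmod{2m}$ and no cells below dimension $2^k$, and a class $e\in H^{2^k}X$ with $\Theta_{k,m}e\neq0$.

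\emph{Step 1: an invariant class.} For $1\leq a\leq m$, put $s_a=2^{k-2}(2^a-1)$. Multiplication by $2$ modulo $\mu$ rotates binary expansions of length $m$. So the least positive residue of $s_a$ contains the binary digit $2^{m-3}$, and that of $2s_a$ contains the digit $2^{m-2}$. In particular,
\begin{equation}\label{eq:residues}
\text{neither $s_a$ nor $2s_a$ is congruent modulo $\mu$ to one of $1,\ldots,\ell+1$.}
\end{equation}

The skeleton $X^{(2^k)}$ is a wedge of spheres. Lift $e$ to a map $X^{(2^k)}\to S^{2^k}$, and compose with the unit to get a map to $\Sigma^{2^k}\Omega^{C_4}$. The other cells of $X$ have dimension $2^{k+a}-i$ with $1\leq a\leq m$ and $0\leq i\leq\ell$. The obstruction to extending over such a cell lies in
\[ \pi^{C_4}_{4s_a-(i+1)}\Omega, \]
which vanishes by \eqref{eq:residues} and Theorem~\ref{thm:gap}. So the map extends over $X$. Its image is a $\gamma$-invariant class $\tilde e\in\cK^{2^k}X$ that restricts to $e$ on $X^{(2^k)}$.

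\emph{Step 2: every lift of $e$ is invariant.} A cell of dimension $2^{k+a}-i$ with $a\geq1$ contributes to $\cK^{2^k}X$ only if $2\mu$ divides $4s_a-i$. By \eqref{eq:residues}, this forces $i=0$. Then $\mu$ divides $s_a$, so $a=m$.

A class in $\cK^{2^k}X$ that vanishes on $X^{(2^k)}$ is therefore pulled back from the wedge of the top cells of $X$. Such a class is fixed by $\gamma$, since $\gamma$ fixes $\pi_*^e\cK$. Combining this with Step 1, we see that every class restricting to $e$ on $X^{(2^k)}$ is fixed by $\gamma$.

\emph{Step 3: comparison with projective space.} Let $K=K(2m)$. By Theorem~\ref{thm:model}, there is a nonequivariant map $\alpha\colon K\to\cK$ that sends $1$ to $1$. Regard $e$ as a class in $K^{2^k}X$. By Step 2,
\[ (\gamma\alpha-\alpha)(e)=0. \]
Since $\cK$ is a finite wedge of suspensions of $K$, the map $\gamma\alpha-\alpha$ is a finite list of elements of $K^*K$. Theorem~\ref{thm:detection} therefore gives
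\begin{equation}\label{eq:contradiction}
(\gamma\alpha-\alpha)(x^N)=0\qquad\text{in } \cK^*P=\cK^*[x]/(x^{2^mN+1}).
\end{equation}

We now compute the left-hand side. The composite $\alpha\iota\colon BP\to\cK$ corresponds to a $BP_*$-linear map $BP_*BP\to\pi^e_*\cK$ that sends $1$ to $1$ and kills $I_{2m}$. By the formula for the total operation on $x^N$ in Section~\ref{sec:detection},
\[ \alpha(x^N)=x^N+\sum_{a=1}^m\lambda_ax^{2^aN},\qquad\lambda_a\in\pi_*^e\cK. \]
Since $N$ is a power of $2$, Theorem~\ref{thm:model}(2) shows that, in $\cK^*P$,
\[ \gamma(x^N)=x^N+t^Nx^{2^mN},\qquad \gamma(x^{2^aN})=x^{2^aN}\quad(a\geq1). \]
So $(\gamma\alpha-\alpha)(x^N)=t^Nx^{2^mN}\neq0$, which contradicts \eqref{eq:contradiction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kuhn}]
A bounded below spectrum with finite cohomology has the same cohomology as a finite spectrum. Indeed, a homology decomposition builds its $2$-completion from finitely many completed spheres and Moore spectra. The attaching maps vanish in homology, so they have finite order and are already defined before completion.

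After a shift, we may assume that $M$ lies in degrees $[-\ell,0]$ and has a nonzero class $y$ in degree $0$. Let $d$ and $k_0$ be as in Theorem~\ref{thm:main}. A finite realization of $M\otimes\Phi(k,k+d)$ would be $(k,d,\ell)$-sparse. All operations of positive degree kill $y$, so the Cartan formula gives
\[ \Theta_{k,d}(y\otimes w^{2^k})=y\otimes w^{2^{k+d}}\neq0. \]
For $k\geq k_0$, this contradicts Theorem~\ref{thm:main}.
\end{proof}

For the last theorem we recall the Krull filtration $\cU_0\subset\cU_1\subset\cdots$ of the category of unstable modules; see \cite{Kuhn14}. The category $\cU_0$ consists of the locally finite modules, and every finitely generated unstable module lies in some $\cU_n$. Let $F(1)\subset\F[w]$ be spanned by the $w^{2^i}$, and let $\bar T$ be the reduced Lannes functor. If $n\geq 1$ and $L\in\cU_n$ is finitely generated, then $M=\bar T^nL$ is a finite module with an action of $\Sigma_n$, and there is a natural map
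\begin{equation}\label{eq:krull}
L\longrightarrow\bigl(M\otimes F(1)^{\otimes n}\bigr)^{\Sigma_n}
\end{equation}
whose kernel and cokernel are finitely generated and lie in $\cU_{n-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:unstable}]
Induction on $n$ using \eqref{eq:krull} shows that a finitely generated module in $\cU_n$ is concentrated in degrees $i+i'$, where $i\geq0$ is bounded and $i'$ has at most $n$ nonzero binary digits.

Suppose that $L=H^*X$ is infinite, and let $n\geq1$ be minimal with $L\in\cU_n$. Then $M=\bar T^nL$ is nonzero and finite, say with top degree $\tau$. Let $d$ be given by Theorem~\ref{thm:kuhn} for $M$, and let $k$ be large. Let $B$ be a sum of $n-1$ distinct powers of $2$, each greater than $2^{k+d+1}$. Consider the range of degrees
\[ B+2^k\leq j\leq B+2^{k+d}+\tau. \]
For $j$ in this range and $i$ bounded, $j-i$ has at least $n$ nonzero binary digits. So the kernel and cokernel of \eqref{eq:krull} vanish in this range.

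A monomial of $F(1)^{\otimes n}$ that contributes to this range must have $n$ distinct exponents. These are the $n-1$ summands of $B$ and one of $2^k,\ldots,2^{k+d}$. The group $\Sigma_n$ permutes such monomials freely. Steenrod operations that stay within the range act trivially on the $n-1$ large factors. So the truncation of $L$ to this range is
\[ \Sigma^BM\otimes\Phi(k,k+d). \]
This truncation is realized by a skeletal subquotient of the $2$-completion of $X$, contrary to Theorem~\ref{thm:kuhn}.
\end{proof}

\end{document}
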